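\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{condition}[thm]{Condition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\numberwithin{equation}{section}

\title{Homological percolation for Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

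\begin{document}
\maketitle

\begin{abstract}
A cycle in an excursion set of a Gaussian field on a large $n$-dimensional torus is called giant if its homology class in the torus is not zero. Bobrowski and Skraba conjectured that all giant $k$-cycles appear at one sharp threshold, and that these thresholds increase strictly with $k$. We prove sharpness and strict ordering, with gaps that are uniform in the size of the torus, for all $n$ and $k$. We also prove that the threshold in degree $n/2$ is $0$. In the other degrees our thresholds may depend on the size of the torus, and we do not show that they converge. The covariance may change sign and decay at an arbitrarily slow polynomial rate, so random Laplace eigenfunctions are included. The same results hold on $\RP^n$, where they show that a random real hypersurface of large even degree carries the ambient homology exactly in the degrees below $n/2$. The main probabilistic step is a variance bound for every invariant functional that is Lipschitz for the uniform norm.
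\end{abstract}

\tableofcontents

\section{Introduction}\label{s.intro}

This article is about the levels at which the excursion sets of a smooth Gaussian field start to wrap around the underlying manifold. We prove a general variance bound and combine it with Lusternik--Schnirelmann theory. This gives a description of the successive phase transitions of the excursion sets, and then of the position of the nodal set in the manifold.

Fix $n\geq 2$. Let $M$ be either the flat torus $\T^n=\R^n/\Z^n$ or the round projective space $\RP^n$. Let $G$ be the group of translations in the first case and $SO(n+1)$ in the second. We write $M_L$ for $M$ with all distances multiplied by $L$, where $L$ ranges over an unbounded subset of $[2,+\infty)$. For each $L$, let $f=f_L$ be a centered, smooth Gaussian field on $M_L$, with \textbf{covariance} $K(x,y)=\E[f(x)f(y)]$. Homology has coefficients in a field $\F$. The space of \textbf{giant $k$-cycles} at level $\ell$ is
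\[
\calG_k(\ell)=\calG_k(f,\ell)=\mathrm{Im}\big(H_k(\{f<\ell\})\to H_k(M)\big)\, .
\]
It grows with $\ell$ from $0$ to $H_k(M)$. When $H_k(M)\neq 0$, the first and last \textbf{birth levels} are
\[
T_k^-=\inf\{\ell:\calG_k(\ell)\neq 0\}\, ,\qquad T_k^+=\inf\{\ell:\calG_k(\ell)=H_k(M)\}\, .
\]

\paragraph{Sharp and strictly ordered thresholds.}
In \cite{BS20}, Bobrowski and Skraba simulate several random media on $\T^n$ for $n\leq 4$, among them a Gaussian field. They conjecture that for $1\leq k\leq n-1$ the levels $T_k^-$ and $T_k^+$ concentrate at one deterministic value as $L\to+\infty$, and that these $n-1$ values are strictly increasing in $k$ (Section~2.3 of \cite{BS20}). For centered Gaussian fields they predict that the value in degree $n/2$ is $0$, the central zero of the mean Euler characteristic. We obtain the following result.

\begin{thm}\label{t.main}
Assume Conditions~\ref{c.reg} and~\ref{c.decay} below. If $M=\T^n$, assume also Condition~\ref{c.sym} and that $\F$ has characteristic different from $2$. If $M=\RP^n$, let $\F=\Z/2\Z$. Then there are constants $c>0$ and $C<+\infty$, and deterministic levels $\ell_k=\ell_k(L)$ for $1\leq k\leq n-1$, such that for all large $L$:
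\begin{enumerate}
\item $\E\big[(T_k^--\ell_k)^2\big]+\E\big[(T_k^+-\ell_k)^2\big]\leq C/\log L$;
\item $\ell_k=-\ell_{n-k}$, and in particular $\ell_{n/2}=0$ if $n$ is even;
\item $|\ell_k|\leq C$, and $\ell_{k+1}-\ell_k\geq c$ for $1\leq k\leq n-2$.
\end{enumerate}
\end{thm}

For instance, let $n=2k$ and $\eps>0$. With probability tending to $1$, the set $\{f<-\eps\}$ contains no giant $k$-cycle and the set $\{f<\eps\}$ contains all of them.

One part of the conjecture is not proved here: \textit{we do not show that $\ell_k(L)$ converges when $k\neq n/2$}. By Item~3, every sequence of sizes tending to infinity has a subsequence along which the conjecture holds as stated.

For independent plaquettes and permutohedra, Duncan, Kahle and Schweinhart \cite{DKS} prove a result of the same kind, and leave convergence open for $k\notin\{1,n/2,n-1\}$. The middle degree is treated in \cite{DS} for the plaquette random-cluster model and in \cite{SS} for Voronoi percolation. See also \cite{BS22} for the Boolean model, and \cite{ACCFR} for the origin of the self-dual problem. These models are positively associated, and all of them allow local modifications of the configuration.

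For Gaussian fields, the earlier results that we know concern connected components. In the plane the critical level is $0$. This was shown in \cite{RV20} for the Bargmann--Fock field, and by Muirhead, Rivera and Vanneuville \cite{MRV} without positive correlations. The latter work is the closest to ours. It contains the case of $\T^2$, under somewhat different assumptions, and we take from it the strategy of proving that a threshold level is superconcentrated. In $\R^n$ with $n\geq 3$, for positively correlated fields with fast decay, Severo \cite{Sev} proved that the percolation transition is sharp. Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved that it occurs strictly below the level $0$. Theorem~\ref{t.main} covers all degrees, and it uses \textit{neither positive association nor finite energy}. Random eigenfunctions have neither property.

\paragraph{The homology carried by the nodal set.}
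Items 2 and 3 imply that $\ell_k$ is negative and bounded away from $0$ when $k<n/2$. This has the following consequence.

\begin{thm}\label{t.nodal}
Under the assumptions of Theorem~\ref{t.main}, there are $c>0$ and $C<+\infty$ such that the following holds for each $\ell\in[-c,c]$. With probability at least $1-C/\log L$, the map
\[
H_k(\{f=\ell\})\to H_k(M)
\]
is onto for all $1\leq k<n/2$ and is zero for all $k>n/2$. If $M=\RP^n$, it is also zero for $k=n/2$.
\end{thm}

So with high probability the zero set of a Kostlan polynomial, or of a random spherical harmonic, of large even degree contains a cycle homologous to $\RP^k$ if and only if $k<n/2$. For $n\geq 3$, it has in particular a component of macroscopic diameter.

\paragraph{Conditions on the Gaussian fields.}
The constants $A<+\infty$ and $a\in(0,1/2]$ below do not depend on $L$. Unless stated otherwise, the constants $c$ and $C$ depend only on $n$, $A$, $a$ and $\F$.

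\begin{condition}[Regularity]\label{c.reg}
The field $f$ is centered and a.s.\ smooth, it has variance $1$, and its law is $G$-invariant. We have $\E|\nabla^jf(x)|^2\leq A$ for $j\leq 4n+12$, and $\E[(\partial_vf(x))^2]\geq 1/A$ for every unit tangent vector $v$.
\end{condition}

\begin{condition}[Decay up to a mesoscopic scale]\label{c.decay}
If $0<d(x,y)\leq L^a$, then $|K(x,y)|\leq A\,d(x,y)^{-a}$.
\end{condition}

\begin{condition}[Symmetry, for the torus only]\label{c.sym}
The law of $f$ is invariant under permutations and sign changes of the coordinates.
\end{condition}

Nothing is assumed at distances greater than $L^a$. This matters for eigenfunctions of the torus, whose covariance can return to $\pm1$. In Appendix~\ref{ss.examples} we check the conditions for the field of \cite{BS20}, for arithmetic random waves with $n\geq 3$, for Kostlan polynomials and for spherical harmonics.

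\paragraph{The superconcentration result.}
Let $dy$ be the volume measure of $M_L$, normalized to have mass $1$. For a $G$-invariant field, the number
\[
\theta=\Big(\int K(x,y)^2\,dy\Big)^{1/2}
\]
does not depend on $x$.

\begin{thm}\label{t.var}
Let $B<+\infty$ and $b\in(0,1]$. Let $f$ be a centered, a.s.\ smooth, $G$-invariant Gaussian field on $M_L$ with $\E f(x)^2\leq 1$, $\E|\nabla f(x)|^2\leq B^2$ and $\theta\leq BL^{-b}$. Let $\Phi:C^0(M_L)\to\R$ be $G$-invariant and $1$-Lipschitz for the uniform norm. Then
\[
\var\Phi(f)\leq\frac{C(n,B,b)}{\log L}\, .
\]
\end{thm}

\begin{remark}
Bounds of this kind are proved for the maximum in \cite{Cha,Tan} and for planar thresholds in \cite{MRV}. These proofs locate a distinguished critical point and use the pointwise decay of $K$. Theorem~\ref{t.var} needs only an average of $K^2$, and nothing on the structure of $\Phi$.
\end{remark}

\paragraph{Proof sketch.}
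We express $\var\Phi(f)$ by interpolating between $f$ and an independent copy. When $\Phi$ is a birth level, the integrand is the mean of $K$ evaluated at the pivotal points of two correlated fields; see \cite{RV19,BMR} for formulas of this type for topological events. When the two fields are weakly correlated, hypercontractivity shows that the integrand is polynomially small in $L$. The integrand is a power series with non-negative coefficients, so it stays small until the correlation is within $O(1/\log L)$ of $1$.

Item 1 of Theorem~\ref{t.main} follows because the symmetries of the torus act irreducibly on $H_k(\T^n)$. This use of irreducibility is due to \cite{DKS}; we replace their use of the Harris inequality by a compactness argument. Item 2 is Poincar\'e duality, as in \cite{BS20,DKS}.

For Item 3, we push a giant $(k+1)$-cycle down the gradient flow for a unit time. Its level drops by a fixed amount, except near points that are almost critical. These points do not percolate, so the parts of the cycle that stay behind are small. As in the classical argument of Lusternik and Schnirelmann (see \cite{CLOT}), the rest of the cycle still contains a giant $k$-cycle.

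\paragraph{Outline.}
Theorem~\ref{t.var} is proved in Section~\ref{s.var}. Section~\ref{s.top} contains the topological arguments, which are deterministic. In Section~\ref{s.sparse} we show that almost critical points do not percolate. Theorems~\ref{t.main} and~\ref{t.nodal} are deduced in Section~\ref{s.proof}. Appendix~\ref{s.app} lists the classical results that we use and treats the examples.

\section{Superconcentration for invariant functionals: the proof of Theorem~\ref{t.var}}\label{s.var}

\begin{proof}[Proof of Theorem~\ref{t.var}]
\textit{Step 1: reduction to finite dimension.} Project $f$ orthogonally onto the sum of the first $N$ eigenspaces of the Laplacian. This projection commutes with $G$, so the new field is $G$-invariant. It does not increase $\E\int f^2$, $\E\int|\nabla f|^2$ or the Hilbert--Schmidt norm $\theta$ of the covariance operator. By invariance, the new field therefore satisfies the same hypotheses. By the Sobolev embedding, it converges to $f$ in $L^2(\Pro;C^0(M_L))$ as $N\to+\infty$.

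We may thus assume that $f$ is the standard Gaussian vector of a finite-dimensional Euclidean space $(E,\langle\cdot,\cdot\rangle)$ of smooth functions. The group $G$ acts linearly on $E$ and preserves the law of $f$, so it acts by isometries. The function $K_x=K(x,\cdot)$ belongs to $E$, and $u(x)=\langle u,K_x\rangle$ for $u\in E$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e.rk}
\|u\|_\infty\leq\|u\|_E\, ,\qquad\|\nabla u\|_\infty\leq B\|u\|_E\, .
\end{equation}

\textit{Step 2: the gradient of $\Phi$.} By \eqref{e.rk}, $\Phi$ is $1$-Lipschitz on $E$. So it has a gradient $V=V[f]\in E$ almost everywhere, with $\|V\|_E\leq 1$. The Lipschitz property for the uniform norm gives more:
\begin{equation}\label{e.dualnorm}
\langle V,u\rangle\leq\|u\|_\infty=\max_x|\langle K_x,u\rangle|\qquad\text{for all }u\in E\, .
\end{equation}
Hence $V$ lies in the convex hull of the compact set $\{\pm K_x:x\in M_L\}$, and so $\int V(y)^2dy\leq\theta^2$. Since $\Phi$ and the law of $f$ are $G$-invariant, so is the law of the random function $V$. As $G$ is transitive,
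\begin{equation}\label{e.small}
\E[V(x)^2]\leq\theta^2\qquad\text{for all }x\in M_L\, .
\end{equation}

\textit{Step 3: interpolation.} Let $f'$ be an independent copy of $f$. For $t\in[0,1]$, let
\[
f_t=tf+\sqrt{1-t^2}\,f'\, ,\qquad W_t=\E\big[V[f_t]\,\big|\,f\big]\, ,\qquad h(t)=\E\langle V,W_t\rangle\, .
\]
By Lemma~\ref{l.gauss},
\begin{equation}\label{e.interp}
\var\Phi(f)=\int_0^1h(t)\,dt\, ,\qquad h(t)=\sum_{m\geq0}c_mt^m\, ,\qquad c_m\geq 0\, ,\quad\sum_mc_m\leq1\, .
\end{equation}
In particular the variance is at most $1$, so we may assume that $L$ is large.

Let $p=2+4n/b$ and $t_0=(p-1)^{-1/2}<1$. Hypercontractivity and \eqref{e.small} give $\E|W_{t_0}(x)|^p\leq\theta^p$ for all $x$. Choose an $L^{-b}$-dense subset of $M_L$ with at most $CL^{2n}$ points. Since $\|W_{t_0}\|_E\leq1$, the function $W_{t_0}$ is $B$-Lipschitz. We apply \eqref{e.dualnorm} with $u=W_{t_0}$ and bound the maximum over the dense subset by the $\ell^p$ norm. This gives, for large $L$,
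\[
h(t_0)\leq\E\|W_{t_0}\|_\infty\leq(CL^{2n})^{1/p}\,\theta+BL^{-b}\leq L^{-b/4}\, .
\]

\textit{Step 4: all values of $t$.} For $t\leq t_0$ we have $h(t)\leq h(t_0)$. For $t=t_0^s$ with $s\in(0,1)$, H\"older's inequality and \eqref{e.interp} give
\[
h(t)\leq\Big(\sum_mc_mt_0^m\Big)^s\Big(\sum_mc_m\Big)^{1-s}\leq L^{-bs/4}=t^q\, ,\qquad\text{where }q=\frac{b\log L}{4\log(1/t_0)}\, .
\]
Therefore $\var\Phi(f)\leq L^{-b/4}+1/q$.
\end{proof}

The next lemma shows that Theorem~\ref{t.var} applies to our fields.

\begin{lemma}\label{l.theta}
Conditions~\ref{c.reg} and~\ref{c.decay} imply that $\theta\leq CL^{-a^2}$.
\end{lemma}

\begin{proof}
Since $\theta\leq1$, we may assume that $L$ is large. Let $\mu$ be the uniform probability measure on a ball of radius $L^a/2$, and let $\nu=\mu-dy$. The kernel $K^2$ is positive semi-definite, and $\int K(x,y)^2dy=\theta^2$ for every $x$. Hence
\[
0\leq\iint K^2\,d\nu\,d\nu=\iint K^2\,d\mu\,d\mu-\theta^2\, .
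\]
By Condition~\ref{c.decay}, and since $2a<n$, the last integral is at most $C(L^a)^{-2a}$.
\end{proof}

\section{Birth levels of a smooth function}\label{s.top}

In this section $f$ is a deterministic smooth function on $M_L$, the field $\F$ is as in Theorem~\ref{t.main}, and $1\leq k\leq n-1$.

\subsection{Stability, symmetry and duality}

\begin{notation}
For a non-empty set $D\subseteq H_k(M)\setminus\{0\}$, let
\[
T(D)=T(f,D)=\inf\{\ell:\calG_k(f,\ell)\cap D\neq\emptyset\}\, .
\]
This definition makes sense for every continuous $f$, and $\min f\leq T(D)\leq\max f$.
\end{notation}

\begin{lemma}\label{l.lip}
The functionals $T(D)$, $T_k^-$ and $T_k^+$ are $G$-invariant and $1$-Lipschitz for the uniform norm.
\end{lemma}

\begin{proof}
The group $G$ is connected, so it acts trivially on $H_k(M)$. If $\|f-g\|_\infty\leq\delta$, then $\{f<\ell\}\subseteq\{g<\ell+\delta\}$, and so $\calG_k(f,\ell)\subseteq\calG_k(g,\ell+\delta)$.
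\end{proof}

Let $\Gamma$ be the group of signed permutations of the coordinates if $M=\T^n$, and the trivial group if $M=\RP^n$. When $\F$ is infinite, concentration for each single class says nothing about $T_k^-$, because the first class to be born is random. The following lemma reduces the problem to finitely many functionals.

\begin{lemma}\label{l.cover}
Assume that $\F$ is finite or that $\F=\R$. There are non-empty sets $D_1,\dots,D_r\subseteq H_k(M)\setminus\{0\}$, which depend neither on $f$ nor on $L$, such that
\[
T_k^-=\min_iT(D_i)\qquad\text{and}\qquad T_k^+\leq\min_i\max_{\gamma\in\Gamma}T(\gamma D_i)\, .
\]
\end{lemma}

\begin{proof}
It is enough to cover $H_k(M)\setminus\{0\}$ by finitely many sets $D$ with the following property: for any choice of $\alpha_\gamma\in\gamma D$, the family $(\alpha_\gamma)_{\gamma\in\Gamma}$ spans $H_k(M)$.

We first check that the $\Gamma$-orbit of any class $\alpha\neq0$ spans $H_k(M)$. This is clear for $\RP^n$, where $H_k(M)$ is a line. For the torus, $H_k(M)=\Lambda^k\F^n$, with its standard basis $(e_I)_{|I|=k}$. Since the characteristic is not $2$, the group of sign changes acts on the lines $\F e_I$ by distinct characters. So the span of the orbit contains some $e_I$. Applying permutations, we see that it contains all of them.

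If $\F$ is finite, we take the singletons. If $\F=\R$, we use that spanning is an open condition. Each $\alpha\neq0$ then lies in an open cone with the required property, and finitely many of these cones cover the unit sphere.
\end{proof}

\begin{lemma}\label{l.dual}
Let $\ell$ be a regular value of $f$.
\begin{enumerate}
\item The space $\calG_k(f,\ell)$ is the annihilator of $\calG_{n-k}(-f,-\ell)$ for the intersection pairing.
\item The image of $H_k(\{f=\ell\})$ in $H_k(M)$ is $\calG_k(f,\ell)\cap\calG_k(-f,-\ell)$.
\end{enumerate}
Moreover, $T_k^+(f)=-T^-_{n-k}(-f)$.
\end{lemma}

\begin{proof}
The sets $X=\{f\leq\ell\}$ and $Y=\{f\geq\ell\}$ are compact manifolds with boundary, so they have the same homology as their interiors. A class $\alpha\in H_k(M)$ lies in $\calG_k(f,\ell)$ if and only if it vanishes in $H_k(M,M\setminus Y)$. By Lemma~\ref{l.algtop}, this means that its Poincar\'e dual restricts to $0$ on $Y$. Since $\F$ is a field, this is Item 1. Item 2 is the exactness of the Mayer--Vietoris sequence
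\[
H_k(X\cap Y)\to H_k(X)\oplus H_k(Y)\to H_k(M)\, .
\]
By Item 1, $\calG_k(f,\ell)=H_k(M)$ if and only if $\calG_{n-k}(-f,-\ell)=0$. Regular values are dense by Sard's theorem, so the last assertion follows.
\end{proof}

\subsection{Lowering the degree lowers the level}

\begin{notation}\label{n.crit}
For $\ell\in\R$ and $\eps>0$, let
\[
\calC(f,\ell,\eps)=\{|f-\ell|\leq\eps\text{ and }|\nabla f|\leq2\eps\}\cup\{|f|\geq1/\eps\}\, .
\]
Let $\calU(\ell,\eps)$ be the open set of points at distance less than $2$ from $\calC(f,\ell,\eps)$. The set $\{|f|\geq 1/\eps\}$ is included only in order to bound $|\ell_k|$ in Section~\ref{s.proof}.
\end{notation}

\begin{prop}\label{p.LS}
Let $1\leq k\leq n-2$. Assume that each component of $\calU=\calU(\ell,\eps)$ lies in a contractible subset of $M_L$. If $\calG_{k+1}(\ell+\eps)\neq0$, then $\calG_k(\ell-\eps)\neq0$.
\end{prop}

\begin{proof}
Let $X=\{f<\ell-\eps\}$, and let $(\varphi_t)$ be the flow of the Lipschitz vector field
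\[
-\frac{\nabla f}{\max(|\nabla f|,2\eps)}\, .
\]
Its speed is at most $1$. The function $f$ does not increase along the flow, and it decreases at rate at least $2\eps$ wherever $|\nabla f|\geq2\eps$.

Take $x$ with $f(x)<\ell+\eps$ and suppose that $\varphi_1(x)\notin X$. Then the trajectory $(\varphi_t(x))_{t\in[0,1]}$ stays in $\{|f-\ell|\leq\eps\}$, and $f$ drops by less than $2\eps$ along it. So the trajectory meets $\calC(f,\ell,\eps)$, and $\varphi_1(x)\in\calU$. Thus $\varphi_1$ maps $\{f<\ell+\eps\}$ into $X\cup\calU$. Since $\varphi_1$ is homotopic to the identity, some class $\alpha\neq0$ in $H_{k+1}(M)$ comes from $H_{k+1}(X\cup\calU)$.

The ring $H^*(M)$ is generated by $H^1(M)$, both for the torus and for $\RP^n$ with coefficients in $\Z/2\Z$. So some product of $k+1$ classes of degree one does not vanish on $\alpha$. In particular, there is $\omega\in H^1(M)$ with $\alpha\frown\omega\neq0$. By the assumption on $\calU$, the class $\omega$ restricts to $0$ on $\calU$, so it comes from some $\bar\omega\in H^1(M,\calU)$.

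Let $\bar\alpha$ be the image of $\alpha$ in $H_{k+1}(M,\calU)$, and let $i:(X,X\cap\calU)\to(M,\calU)$ be the inclusion. By excision, $H_{k+1}(X,X\cap\calU)\simeq H_{k+1}(X\cup\calU,\calU)$, so $\bar\alpha=i_*\beta$ for some $\beta\in H_{k+1}(X,X\cap\calU)$. The class $\beta\frown i^*\bar\omega$ belongs to $H_k(X)$. By naturality of the cap product, its image in $H_k(M)$ is $\bar\alpha\frown\bar\omega=\alpha\frown\omega\neq0$.
\end{proof}

\section{Almost critical points do not percolate}\label{s.sparse}

In this section we check the hypothesis of Proposition~\ref{p.LS}, for an $\eps$ that does not depend on $L$.

\begin{prop}\label{p.sparse}
Assume Conditions~\ref{c.reg} and~\ref{c.decay}. There are $\eps>0$ and $c>0$ such that the following holds for all large $L$ and all $\ell\in\R$. With probability at least $1-\exp(-L^c)$, every component of $\calU(\ell,\eps)$ has diameter at most $L^a$.
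\end{prop}

The proof is a union bound over well-separated subsets of a long path. The subsets are built on a binary tree, as in the work of Sznitman and R\'ath on random interlacements \cite{Szn,Rat}.

\subsection{Sparse subsets of a path}

Write $\|\cdot\|$ for the supremum norm on $\R^n$. Two points $z,z'\in\Z^n$ are adjacent if $\|z-z'\|=1$.

\begin{lemma}\label{l.tree}
Let $\lambda\geq40$ and $m\geq1$ be integers. There is a family $\calS$ of at most $(5\lambda)^{2n2^m}$ subsets of $\Z^n\cap[-3\lambda^m,3\lambda^m]^n$, each with $2^m$ elements, such that:
\begin{enumerate}
\item every connected subset of $\Z^n$ with a point of norm less than $\lambda^m$ and a point of norm at least $2\lambda^m$ contains a member of $\calS$;
\item if $z\in S\in\calS$, then $S\setminus\{z\}$ splits into $m$ groups, where the $j$-th group consists of $2^{j-1}$ points at distance at least $\lambda^j/2$ from $z$.
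\end{enumerate}
\end{lemma}

\begin{proof}
We define families $\calS_j(z)$ for $z\in\lambda^j\Z^n$, and take $\calS=\calS_m(0)$. Let $\calS_0(z)=\{\{z\}\}$. For $j\geq1$, let $\calS_j(z)$ consist of the sets $S_1\cup S_2$ where, for $i=1,2$,
\[
S_i\in\calS_{j-1}(z_i)\, ,\qquad z_i\in\lambda^{j-1}\Z^n\, ,\qquad\|z_i-z\|=i\lambda^j\, .
\]
By induction, the members of $\calS_j(z)$ lie within distance $3\lambda^j$ of $z$. So $S_1$ and $S_2$ are at distance at least $\lambda^j-6\lambda^{j-1}\geq\lambda^j/2$ from each other. This gives the cardinality of the sets and Item 2. There are at most $(5\lambda)^n$ choices for each $z_i$, so by induction $\calS_j(z)$ has at most $(5\lambda)^{2n(2^j-1)}$ members.

For Item 1, we show by induction that a connected set contains a member of $\calS_j(z)$ if it has a point at distance less than $\lambda^j$ from $z$ and a point at distance at least $2\lambda^j$ from $z$. This is clear for $j=0$. For $j\geq1$, the set contains points $y_1,y_2$ with $\|y_i-z\|=i\lambda^j$. Let $z_i$ be a point of $\lambda^{j-1}\Z^n$ with $\|z_i-y_i\|<\lambda^{j-1}$. Since $\|z_i-z\|$ is a multiple of $\lambda^{j-1}$, it equals $i\lambda^j$. Moreover $\|y_{3-i}-z_i\|\geq\lambda^j\geq2\lambda^{j-1}$. So the induction hypothesis applies at $z_1$ and at $z_2$.
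\end{proof}

\subsection{A sparse set is unlikely to be almost critical}

Let $Q_z=z+[-5,5]^n$.

\begin{lemma}\label{l.prob}
For each $B\geq1$ there are an integer $\lambda\geq40$ and a number $\eps>0$, depending only on $n$, $a$ and $B$, with the following property. Let $m\geq1$, and let $g$ be a centered smooth Gaussian field on $[-4\lambda^m,4\lambda^m]^n$ with covariance $K_g$. Assume that, for all $x\neq y$:
\begin{itemize}
\item $\E[(\partial^\alpha g(x))^2]\leq B$ whenever $|\alpha|\leq4n+12$;
\item the covariance matrix of $(g(x),\nabla g(x))$ is at least $B^{-1}\mathrm{Id}$;
\item $|K_g(x,y)|\leq B\|x-y\|^{-a}$.
\end{itemize}
Then, for every $\ell\in\R$,
\[
\Pro\big[\exists S\in\calS,\ \forall z\in S,\ Q_z\cap\calC(g,\ell,\eps)\neq\emptyset\big]\leq2\cdot2^{-2^m}\, .
\]
\end{lemma}

\begin{proof}
Here $c$ and $C$ depend only on $n$, $a$ and $B$. Fix $S\in\calS$, and let $N=2^m$ and $s=n+3$.

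\textit{Step 1: choice of $\lambda$.} Let $z\neq z'$ in $S$. Then $\|z-z'\|\geq20$, so $|K_g|\leq C\|z-z'\|^{-a}$ on $Q_z\times Q_{z'}$. By the Cauchy--Schwarz inequality, the derivatives of $K_g$ of order at most $4s$ are bounded by $B$. Lemma~\ref{l.analysis} then gives $\|K_g\|_{C^{2s}(Q_z\times Q_{z'})}\leq C\|z-z'\|^{-a/2}$. By Item 2 of Lemma~\ref{l.tree}, we can fix $\lambda$ so large that, for every $z\in S$,
\begin{equation}\label{e.rows}
\sum_{z'\in S\setminus\{z\}}\|K_g\|_{C^{2s}(Q_z\times Q_{z'})}\leq C\sum_{j\geq1}2^j\lambda^{-aj/2}\leq\frac{1}{2(n+1)B}\, .
\end{equation}
Let $\delta=\frac12(5\lambda)^{-2n}$. It is enough to show that the probability that all the cubes $Q_z$, $z\in S$, meet $\calC(g,\ell,\eps)$ is at most $2\delta^N$.

\textit{Step 2: cubes where $g$ is large.} For $|\alpha|\leq s$ and $x\in Q_0$, consider the Gaussian vector $Y_{\alpha,x}=(\partial^\alpha g(z+x))_{z\in S}$. By \eqref{e.rows}, its covariance matrix has operator norm at most $2B$. Hence
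\[
\E\exp\big(|Y_{\alpha,x}|^2/(8B)\big)\leq2^{N/2}\, .
\]
By the Sobolev inequality, $\sum_{z\in S}\|g\|^2_{C^2(Q_z)}$ is at most $C$ times the average of $|Y_{\alpha,x}|^2$ over $\alpha$ and $x$. Jensen's inequality gives
\[
\E\exp\Big(c\sum_{z\in S}\|g\|^2_{C^2(Q_z)}\Big)\leq2^{N/2}\, .
\]
Call $z$ \emph{tame} if $\|g\|_{C^2(Q_z)}\leq\Lambda$. The probability that at least $N/2$ points of $S$ are not tame is at most $(2e^{-c\Lambda^2})^{N/2}$. We fix $\Lambda\geq1$ so that this is at most $\delta^N$.

\textit{Step 3: tame cubes.} Let $1/\eps$ be an integer greater than $\Lambda$. Suppose that $z$ is tame and that $Q_z$ meets $\calC(g,\ell,\eps)$. Then $|g-\ell|\leq\eps$ and $|\nabla g|\leq2\eps$ at some point of $Q_z$. So there is $y_z\in Q_z\cap\eps\Z^n$ with
\begin{equation}\label{e.jet}
|g(y_z)-\ell|+|\nabla g(y_z)|\leq C\Lambda\eps\, .
\end{equation}
Fix a subset $S'\subseteq S$ with $N/2$ elements, and points $y_z\in Q_z\cap\eps\Z^n$ for $z\in S'$. There are at most $2^N(11/\eps)^{nN/2}$ such choices. By \eqref{e.rows} and the second hypothesis, the covariance matrix of $(g(y_z),\nabla g(y_z))_{z\in S'}$ is at least $(2B)^{-1}\mathrm{Id}$. The density of this vector is thus at most $C^N$, and the probability that \eqref{e.jet} holds for all $z\in S'$ is at most $(C\Lambda\eps)^{(n+1)N/2}$.

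Summing over all choices, the probability that at least $N/2$ tame cubes meet $\calC(g,\ell,\eps)$ is at most $(C\Lambda^{n+1}\eps)^{N/2}$. We fix $\eps$ so that this is at most $\delta^N$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p.sparse}}

\begin{proof}[Proof of Proposition~\ref{p.sparse}]
Let $o\in M_L$. We identify the tangent space at $o$ with $\R^n$ and set $g=f\circ\exp_o$. For large $L$, the map $\exp_o$ is an embedding on the Euclidean ball of radius $L^a$. On this ball it does not increase distances, and it shrinks them by a factor of at most $2$. In this chart, the derivatives of the metric are bounded uniformly in $L$.

So $g$ satisfies the three hypotheses of Lemma~\ref{l.prob} on the ball of radius $L^a/4$, with some $B=B(n,A)$. For the second hypothesis we use that $g(x)$ and $\nabla g(x)$ are uncorrelated, because the variance is constant. Let $\lambda$ and $\eps$ be given by that lemma. Let $m$ be the largest integer such that $[-4\lambda^m,4\lambda^m]^n$ lies in the ball of radius $L^a/4$. Then $2^m\geq cL^{a\log2/\log\lambda}$.

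Suppose that a component of $\calU(\ell,\eps)$ has diameter greater than $L^a$ and comes within distance $1$ of $o$. Pulling back a path in this component, we obtain a path in $[-3\lambda^m,3\lambda^m]^n$ from the unit ball to the boundary. Each of its points is within distance $4$ of $\exp_o^{-1}\calC(f,\ell,\eps)$. This last set is contained in $\calC(g,\ell,\eps)$, because $\exp_o$ is $1$-Lipschitz.

The points $z\in\Z^n$ within $\|\cdot\|$-distance $1/2$ of the path form a connected set, and for each of them $Q_z$ meets $\calC(g,\ell,\eps)$. By Lemma~\ref{l.tree}, this set contains a member of $\calS$. By Lemma~\ref{l.prob}, this has probability at most $2\cdot2^{-2^m}$. We conclude by a union bound over a $1$-dense set of at most $CL^n$ points $o$.
\end{proof}

\section{The phase transitions: the proofs of Theorems~\ref{t.main} and~\ref{t.nodal}}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
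By the universal coefficient theorem, $T_k^\pm$ depend on $\F$ only through its characteristic. So we may assume that $\F$ is finite or equal to $\R$. We set
\[
\ell_k=\tfrac12\,\E\big[T_k^-+T_k^+\big]\, .
\]

\textit{Item 1.} Let $D_1,\dots,D_r$ be given by Lemma~\ref{l.cover}. Let $\mu_i=\E\,T(D_i)$ and $\mu=\min_i\mu_i$. For $\gamma\in\Gamma$ we have $T(f,\gamma D_i)=T(f\circ\gamma,D_i)$, and $f\circ\gamma$ has the same law as $f$. So $T(\gamma D_i)$ also has mean $\mu_i$. Let
\[
\Delta=\max_{i,\gamma}|T(\gamma D_i)-\mu_i|\, .
\]
By Lemmas~\ref{l.theta} and~\ref{l.lip}, Theorem~\ref{t.var} applies to each of these finitely many functionals. Hence $\E\Delta^2\leq C/\log L$. By Lemma~\ref{l.cover},
\[
\mu-\Delta\leq T_k^-\leq T_k^+\leq\mu+\Delta\, .
\]
It follows that $|\ell_k-\mu|\leq\E\Delta$ and that $|T_k^\pm-\ell_k|\leq\Delta+\E\Delta$.

\textit{Item 2.} The fields $f$ and $-f$ have the same law. So Lemma~\ref{l.dual} gives $\E T_k^+=-\E T_{n-k}^-$ and $\E T_k^-=-\E T_{n-k}^+$.

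\textit{Item 3.} Let $\eps$ be given by Proposition~\ref{p.sparse}, and let $1\leq k\leq n-2$. For large $L$, every set of diameter at most $L^a$ lies in a contractible ball of $M_L$. By Item 1 and Proposition~\ref{p.sparse}, the following three events hold together with probability tending to $1$:
\begin{itemize}
\item each component of $\calU(\ell_{k+1},\eps)$ lies in a contractible set;
\item $T_{k+1}^-<\ell_{k+1}+\eps$;
\item $T_k^-\geq\ell_k-\eps/2$.
\end{itemize}
By Proposition~\ref{p.LS}, the first two imply that $T_k^-\leq\ell_{k+1}-\eps$. The levels $\ell_k$ are deterministic, so $\ell_{k+1}-\ell_k\geq\eps/2$ for large $L$.

Finally, $\{f<-1/\eps\}\subseteq\calU(0,\eps)$. So Proposition~\ref{p.sparse} shows that $T_1^-\geq-1/\eps$ with probability tending to $1$. By Item 1, $\ell_1\geq-1-1/\eps$ for large $L$. Since $\ell_1\leq\ell_k\leq\ell_{n-1}=-\ell_1$, all the $\ell_k$ are bounded.
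\end{proof}

\begin{remark}
On the torus, Condition~\ref{c.sym} and the restriction on $\F$ serve only to compare $T_k^-$ with $T_k^+$. Without them, the same proof gives $\var T_k^\pm\leq C/\log L$, $\E T_k^+=-\E T^-_{n-k}$ and $\E T_{k+1}^--\E T_k^-\geq c$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t.nodal}]
We may assume that $L$ is large. Let $4c$ be the gap in Item 3 of Theorem~\ref{t.main}. By Item 2, $\ell_k=(\ell_k-\ell_{n-k})/2$. So $\ell_k\leq-2c$ if $k<n/2$, and $\ell_k\geq2c$ if $k>n/2$. We apply Item 1 and Chebyshev's inequality to $f$ and to $-f$. With probability at least $1-C/\log L$, we have
\[
T_k^+(\pm f)<-c\quad\text{for }1\leq k<n/2\, ,\qquad T_k^-(f)>c\quad\text{for }n/2<k\leq n-1\, .
\]
By Lemma~\ref{l.bul}, $\ell$ is a.s.\ a regular value. For $k\neq n/2$ and $k\leq n-1$, the result now follows from Item 2 of Lemma~\ref{l.dual}. For $k\geq n$ it is trivial.

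Let $M=\RP^n$ and $k=n/2$. Then $H_k(M)$ is a line. By Item 1 of Lemma~\ref{l.dual}, one of $\calG_k(f,\ell)$ and $\calG_k(-f,-\ell)$ is zero, and so is their intersection.
\end{proof}

\appendix

\section{Classical tools and examples}\label{s.app}

\subsection{Classical results}

\paragraph{Gaussian analysis.}
The first item below follows from the Hermite expansion, and the second is Nelson's hypercontractivity theorem. See \cite{Cha,Jan}.

\begin{lemma}\label{l.gauss}
Let $\xi,\xi'$ be independent standard Gaussian vectors in a Euclidean space, and let $\xi_t=t\xi+\sqrt{1-t^2}\,\xi'$.
\begin{enumerate}
\item Let $\Phi$ be Lipschitz, and let $c_m$ be the squared $L^2$ norm of the component of $\nabla\Phi$ in the $m$-th Wiener chaos. Then $\E\langle\nabla\Phi(\xi),\nabla\Phi(\xi_t)\rangle=\sum_mc_mt^m$ and $\var\Phi(\xi)=\sum_mc_m/(m+1)$.
\item If $p\geq2$ and $t=(p-1)^{-1/2}$, then $\big\|\E[u(\xi_t)\,|\,\xi]\big\|_{L^p}\leq\|u(\xi)\|_{L^2}$ for every square integrable $u$.
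\end{enumerate}
\end{lemma}

The next lemma is Bulinskaya's lemma (Lemma~11.2.10 of \cite{AT}), applied to $(f,\nabla f)$.

\begin{lemma}\label{l.bul}
Under Condition~\ref{c.reg}, each fixed $\ell\in\R$ is a.s.\ a regular value of $f$.
\end{lemma}

\paragraph{Inequalities on a cube.}
We write $\|u\|_{C^j}$ for the largest supremum norm of a partial derivative of $u$ of order at most $j$. We use the Landau--Kolmogorov and Sobolev inequalities in the following form.

\begin{lemma}\label{l.analysis}
Let $Q\subseteq\R^d$ be a cube of side $10$ and let $u$ be smooth on $Q$. Then
\[
\|u\|_{C^j}^2\leq C(d,j)\,\|u\|_{C^0}\|u\|_{C^{2j}}\qquad\text{and}\qquad\|u\|_{C^2}^2\leq C(d)\sum_{|\alpha|\leq d+3}\int_Q(\partial^\alpha u)^2\, .
\]
\end{lemma}

\paragraph{Algebraic topology.}
See Section~3.3 of \cite{Hat} for the following.

\begin{lemma}\label{l.algtop}
Let $M$ be a closed $\F$-oriented $n$-manifold, and let $Y\subseteq M$ be compact and locally contractible. There is an isomorphism $H_k(M,M\setminus Y)\simeq H^{n-k}(Y)$. Together with Poincar\'e duality, it identifies the map $H_k(M)\to H_k(M,M\setminus Y)$ with the restriction $H^{n-k}(M)\to H^{n-k}(Y)$.

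For any pair of spaces $(X,X')$, there is a cap product $H_{k+1}(X,X')\times H^1(X,X')\to H_k(X)$. It satisfies $i_*(\beta\frown i^*\omega)=i_*\beta\frown\omega$ for every map of pairs $i$.
\end{lemma}

\subsection{Fields that satisfy the conditions}\label{ss.examples}

\paragraph{The periodic Bargmann--Fock field.}
Let $K(x,y)$ be proportional to $\sum_{v\in L\Z^n}e^{-|x-y+v|^2}$. This is the kernel used in \cite{BS20}, rescaled and periodized. The three conditions are immediate.

\paragraph{Arithmetic random waves.}
Let $L=\sqrt m$, and let $K(x,y)$ be the average of $\cos(2\pi\xi\cdot(x-y)/L)$ over the points $\xi\in\Z^n$ with $|\xi|^2=m$. Conditions~\ref{c.reg} and~\ref{c.sym} hold, since the frequencies $\xi/L$ have norm $1$ and, by symmetry, $\nabla f(x)$ has covariance $(4\pi^2/n)\mathrm{Id}$.

Suppose that the points $\xi/L$ have discrepancy $O(L^{-\delta})$ with respect to spherical caps, for some $\delta>0$. This is known for $n=3$ and $m\not\equiv0,4,7$ modulo $8$ \cite{Duk,DSP}, and for $n\geq4$ and $m$ odd \cite{Pom,Mal}. Integrating by parts, we compare $K$ with the Fourier transform of the uniform measure on the sphere and obtain
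\[
|K(0,x)|\leq C|x|^{-(n-1)/2}+C|x|L^{-\delta}\, .
\]
So Condition~\ref{c.decay} holds as soon as $a(1+a)\leq\delta$.

\paragraph{Random polynomials of even degree $d$.}
Their restrictions to the unit sphere define fields on $\RP^n$. For Kostlan polynomials, take $L=\sqrt d$. At distance $r$ the covariance is $\cos^d(r/L)\leq e^{-r^2/2}$. For random spherical harmonics, take $L=d$. The covariance is a normalized Gegenbauer polynomial of $\cos(r/L)$, which is $O(r^{-(n-1)/2})$ for $r\leq\pi L/2$ (Section~7.33 of \cite{Sze}).

In normal coordinates, these covariances converge locally with all their derivatives. The limits are the covariances of the Bargmann--Fock field and of the monochromatic wave on $\R^n$ respectively. This gives Condition~\ref{c.reg}.

\begin{thebibliography}{ACCFR83}

\bibitem[ACCFR83]{ACCFR} M.~Aizenman, J.~T. Chayes, L.~Chayes, J.~Fr\"ohlich and L.~Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. \emph{Comm. Math. Phys.}, 92, 1983.

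\bibitem[AT07]{AT} R.~J. Adler and J.~E. Taylor. \emph{Random fields and geometry}. Springer, 2007.

\bibitem[BMR20]{BMR} D.~Beliaev, S.~Muirhead and A.~Rivera. A covariance formula for topological events of smooth Gaussian fields. \emph{Ann. Probab.}, 48, 2020.

\bibitem[BS20]{BS20} O.~Bobrowski and P.~Skraba. Homological percolation and the Euler characteristic. \emph{Phys. Rev. E}, 101, 2020. arXiv:1910.10146.

\bibitem[BS22]{BS22} O.~Bobrowski and P.~Skraba. Homological percolation: the formation of giant $k$-cycles. \emph{Int. Math. Res. Not.}, 2022.

\bibitem[Cha14]{Cha} S.~Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

\bibitem[CLOT03]{CLOT} O.~Cornea, G.~Lupton, J.~Oprea and D.~Tanr\'e. \emph{Lusternik--Schnirelmann category}. American Mathematical Society, 2003.

\bibitem[DKS20]{DKS} P.~Duncan, M.~Kahle and B.~Schweinhart. Homological percolation on a torus: plaquettes and permutohedra. arXiv:2011.11903, 2020.

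\bibitem[DRRV23]{DRRV} H.~Duminil-Copin, A.~Rivera, P.-F. Rodriguez and H.~Vanneuville. Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\geq3$. \emph{Ann. Probab.}, 51, 2023.

\bibitem[DS25]{DS} P.~Duncan and B.~Schweinhart. Topological phases in the plaquette random-cluster model and Potts lattice gauge theory. \emph{Comm. Math. Phys.}, 2025.

\bibitem[DSP90]{DSP} W.~Duke and R.~Schulze-Pillot. Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids. \emph{Invent. Math.}, 99, 1990.

\bibitem[Duk88]{Duk} W.~Duke. Hyperbolic distribution problems and half-integral weight Maass forms. \emph{Invent. Math.}, 92, 1988.

\bibitem[Hat02]{Hat} A.~Hatcher. \emph{Algebraic topology}. Cambridge University Press, 2002.

\bibitem[Jan97]{Jan} S.~Janson. \emph{Gaussian Hilbert spaces}. Cambridge University Press, 1997.

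\bibitem[Mal62]{Mal} A.~V. Malyshev. On the representation of integers by positive quadratic forms. \emph{Trudy Mat. Inst. Steklov.}, 65, 1962.

\bibitem[MRV23]{MRV} S.~Muirhead, A.~Rivera and H.~Vanneuville, with an appendix by L.~K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.}, 51, 2023.

\bibitem[Pom59]{Pom} C.~Pommerenke. \"Uber die Gleichverteilung von Gitterpunkten auf $m$-dimensionalen Ellipsoiden. \emph{Acta Arith.}, 5, 1959.

\bibitem[R\'at15]{Rat} B.~R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.}, 20, 2015.

\bibitem[RV19]{RV19} A.~Rivera and H.~Vanneuville. Quasi-independence for nodal lines. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 55, 2019.

\bibitem[RV20]{RV20} A.~Rivera and H.~Vanneuville. The critical threshold for Bargmann--Fock percolation. \emph{Ann. H. Lebesgue}, 3, 2020.

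\bibitem[Sev22]{Sev} F.~Severo. Sharp phase transition for Gaussian percolation in any dimension. \emph{Ann. H. Lebesgue}, 5, 2022.

\bibitem[SS26]{SS} B.~Schweinhart and M.~Shuman. Voronoi percolation: topological stability and giant cycles. arXiv:2601.00793, 2026.

\bibitem[Sze75]{Sze} G.~Szeg\H{o}. \emph{Orthogonal polynomials}. American Mathematical Society, fourth edition, 1975.

\bibitem[Szn12]{Szn} A.-S. Sznitman. Decoupling inequalities and interlacement percolation on $G\times\Z$. \emph{Invent. Math.}, 187, 2012.

\bibitem[Tan15]{Tan} K.~Tanguy. Some superconcentration inequalities for extrema of stationary Gaussian processes. arXiv:1503.06563, 2015.

\end{thebibliography}

\end{document}
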